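\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\bR{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cN{\mathcal{N}}
\newcommand\cR{\mathcal{R}}
\newcommand\cS{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Steady Navier--Stokes equations in Morrey spaces]
{On the steady Navier--Stokes equations in Morrey spaces:
regular solutions in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the steady Navier--Stokes equations on the torus and in
the whole space have regular solutions for large forces in every
dimension $d$. This was known for $d\le15$. For $d\ge7$ the force
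need only belong to the scale-invariant space $L_{d/3}$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $d\ge5$ and let $\bT^d=\bR^d/\bZ^d$. Functions on
$\bT^d$ are identified with periodic functions on $\bR^d$. We write
$D_i=\partial/\partial x^i$, $D_{ij}=D_iD_j$, $Du=(D_iu)$, and sum
over repeated indices. Given an $\bR^d$-valued force $f$, we study the
steady Navier--Stokes equations
\begin{equation}\label{NS}
-\Delta u+u^iD_iu+DP=f,\qquad \Div u=0
\end{equation}
on $\bT^d$ and in $\bR^d$. They are preserved by the dilations
\begin{equation}\label{dil}
(u,P,f)(x)\ \longmapsto\ (\lambda u,\lambda^2P,\lambda^3f)(\lambda x),
\end{equation}
and so are the norms of $u$ in $L_d$ and of $f$ in $L_{d/3}$. The
energy identity only places $u$ in $L_{2d/(d-2)}$. This suffices for
regularity in dimensions up to four (see \cite{Ge}), but falls short of
$L_d$ when $d\ge5$. The problem is to decide whether every smooth
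force, however large, admits at least one smooth solution.

J.~Frehse and M.~R\r{u}\v{z}i\v{c}ka \cite{FR95a}, \cite{FR95b} gave a
positive answer on the torus for $5\le d\le15$. M.~Struwe \cite{St}
treated $\bR^5$ and $\bT^5$. Y.Y.~Li and Z.~Yang \cite{LY} treated
$\bR^d$, $5\le d\le15$, for bounded forces with compact support. For
locally Lipschitz forces homogeneous of degree $-3$, J.~Bang, C.~Gui,
H.~Liu, Y.~Wang, and C.~Xie \cite{BGLWX} constructed homogeneous
solutions when $4\le d\le16$, and in higher dimensions when the force
is radial and points outward. Small forces in invariant classes can be
handled in all dimensions, see \cite{KY}. For the Dirichlet problem,
solutions regular in the interior exist if $d=5,6$, see \cite{FR94},
\cite{FR96}. We know of no result giving regular solutions for general
large smooth forces on $\bT^d$ or in $\bR^d$ when $d\ge16$.

The large-data proofs go through the head pressure
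$\theta=|u|^2/2+P$. If $\Div f=0$ and
$\omega^{ij}=D_iu^j-D_ju^i$, then
\begin{equation}\label{head}
-\Delta\theta+u^iD_i\theta+\tfrac12|\omega|^2=f\cdot u .
\end{equation}
The number 15 arises as follows. Weighted identities for the pressure
bound $u$ in $L_p$, $p<4$, by means of the norm of $\theta_+$ in $L_s$,
$s>d/2$. In the other direction, \eqref{head} bounds $\theta_+$ in such
an $L_s$ if $f\cdot u\in L_p$ with $p>d/4$. The two requirements on $p$
are compatible only if $d<16$.

We remove this obstruction with an idea taken from N.V.~Krylov's work
\cite{Kr} on linear parabolic equations. There the lower-order
coefficients are measured in Morrey spaces, whose scaling index is
independent of the exponent of summability. Their products with the
solution are estimated by embeddings of Adams type (Lemmas 5.1 and 5.2
of \cite{Kr}), so that low summability does no harm in any dimension.
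We regard $u$ in the term $f\cdot u$ as such a coefficient and measure
it by
$$
K=\sup_{x,\ r\le1}\ r\Big(\fint_{B_r(x)}|u|^2\,dy\Big)^{1/2}.
$$
This gives a bound on $\theta_+$ which is linear in $K$ for every $d$.

A second ingredient takes us to the invariant class of forces. In that
class the weighted identity of Frehse--R\r{u}\v{z}i\v{c}ka and Struwe
loses a logarithm and no longer bounds $K$. It does, however, produce a
ball on which $\theta$ and the radial component of $u$ are much smaller
than $K^2$ and $K$, respectively. We show that these two quantities
control the vorticity in $L_{4/3}$. The outcome is the inequality
$K^2\le NK^{31/16}$ for $K\ge1$.

For example, let $d\ge7$ and $f(x)=|x|^{-3}\sigma(x)$, where $\sigma$
is any bounded Borel vector field. We obtain a solution with
$|u|\le N/|x|$, which is smooth in every open subset of
$\bR^d\setminus\{0\}$ in which $\sigma$ is smooth. Neither smallness
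nor homogeneity of $\sigma$ is required.

Section \ref{sM} collects the facts about Morrey spaces that we need;
one of them, Lemma \ref{level}, is proved in Section \ref{sL}. The
results are stated in Section \ref{sR}. Section \ref{sB} deals with
solutions in a ball, and Section \ref{sA} derives the a priori Morrey
estimate. Section \ref{sI} turns it into an estimate of second
derivatives. The solutions are constructed in Section \ref{sE}.

A few words on notation. The open ball of radius $r$ centered at $x$ is
$B_r(x)$, and $B_r=B_r(0)$. For a Borel set $A$ we denote by $|A|$ its
measure, by $I_A$ its indicator, and by $\fint_A$ the average over it.
Vectors and matrices carry the Euclidean norm, and
$t_\pm=\max(\pm t,0)$. We put
$$
\|g\|_{L_{p,\infty}(A)}=\sup_{t>0}t\,|A\cap\{|g|>t\}|^{1/p},\qquad
\cR g(x)=\int_{\bR^d}|x-y|^{1-d}g(y)\,dy .
$$
By $\cN$ we mean the fundamental solution of $\Delta$ and by $\Gamma$
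the velocity part of the fundamental solution of the Stokes system, so
that $|D^k\cN|+|D^k\Gamma|\le N|x|^{2-d-k}$. A weak solution is a field
$u\in W^1_{2,\loc}$ which, together with some $P$, satisfies \eqref{NS}
in the sense of distributions. The letter $N$ stands for finite
constants, not always the same. Inside a proof they depend only on the
quantities listed in the statement being proved.

\section{Morrey spaces}\label{sM}

For $p\ge1$ and $\beta>0$ set, as in \cite{Kr},
$$
\|g\|_{E_{p,\beta}}=\sup_{x\in\bR^d,\ r\le1}
r^\beta\Big(\fint_{B_r(x)}|g|^p\,dy\Big)^{1/p}.
$$
If the supremum is taken over all $r>0$, we write $\dot E_{p,\beta}$.
The norms of $u$ in $\dot E_{p,1}$ and of $Du,P,\theta$ in
$\dot E_{p,2}$ are invariant under \eqref{dil}.

\begin{remark}
Integration of the distribution function gives, for $1\le s<p$,
\begin{equation}\label{kol}
\|g\|_{L_s(A)}\le N(s,p)|A|^{1/s-1/p}\|g\|_{L_{p,\infty}(A)}.
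\end{equation}
In particular, if $p>2$ and $B$ is a ball of radius $r$, then
\begin{equation}\label{kol2}
r^{d/p}\Big(\fint_B|g|^2\,dx\Big)^{1/2}
\le N(d,p)\|g\|_{L_{p,\infty}(B)}.
\end{equation}
\end{remark}

We use two known inequalities. The first is the trace theorem of
D.R.~Adams \cite{Ad} (see also Theorem 7.2.2 of \cite{AH}), applied to
the measure $|h|^a\,dx$.

\begin{lemma}\label{adams}
Let $1\le a<2$ and $s=2(d-a)/(d-2)$. Then for $w\in W^1_2(\bR^d)$
$$
\int_{\bR^d}|h|^a|w|^s\,dx\le
N(d,a)\|h\|^a_{\dot E_{a,1}}\|Dw\|^s_{L_2}.
$$
\end{lemma}

The second is the Fefferman--Phong inequality in the form given by
F.~Chiarenza and M.~Frasca \cite{CF}.

\begin{lemma}
Let $1<p<2$. Then for $w\in C_0^\infty(\bR^d)$
$$
\|hw\|_{L_p}\le N(d,p)\|h\|_{\dot E_{2,1}}\|Dw\|_{L_p}.
$$
\end{lemma}

Since $\|D\cR g\|_{L_p}\le N\|g\|_{L_p}$, the operator
$g\mapsto h\cR g$ is bounded in $L_p$. By duality,
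\begin{equation}\label{FP}
\|\cR(hw)\|_{L_s}\le N(d,s)\|h\|_{\dot E_{2,1}}\|w\|_{L_s},
\qquad 2<s<\infty .
\end{equation}

Throughout the paper $m$, $\gamma$, and $m^*$ are numbers such that
\begin{equation}\label{m}
2<m<d,\quad m\ge\frac d3,\qquad
\gamma=\frac dm-1\in(0,2],\quad m^*=\frac d\gamma>m .
\end{equation}
If $d\ge7$, we may take $m=d/3$, and then $\gamma=2$ and $m^*=d/2$.

The next lemma is the source of our estimate of $\theta_+$. Only the
second power of $h$ is integrated in it, whatever the dimension.

\begin{lemma}\label{level}
Let $Q=\bT^d$ or $Q=\bR^d$. Let $g,h\ge0$ and $v\in W^1_{2,\loc}$ be
functions on $Q$ such that for all $k>0$
\begin{equation}\label{DG}
\int_{\{k<v<2k\}}|Dv|^2\,dx\le\int_{\{v>k\}}(kgh+g^2)\,dx .
\end{equation}

(a) If $Q=\bT^d$, then
$$
\|v_+\|_{L_{m^*,\infty}(Q)}\le
N\|g\|_{L_{m,\infty}(Q)}\big(1+\|h\|_{E_{2,1}}\big)+N\|v_+\|_{L_1(Q)}.
$$

(b) If $Q=\bR^d$, $v$ tends to zero at infinity, and
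$v(x)=\lambda^\gamma v(\lambda x)$ for some $\lambda>1$, then
$$
\|v_+\|_{L_{m^*,\infty}(Q)}\le
N\|g\|_{L_{m,\infty}(Q)}\big(1+\|h\|_{\dot E_{2,1}}\big).
$$
In both cases $N=N(d,m)$.
\end{lemma}

\section{Main results}\label{sR}

We begin with the periodic problem.

\begin{theorem}\label{T1}
Let $d\ge5$, $q\in(2,\infty)$, and $q\ge d/3$. Then for every
$f\in L_q(\bT^d)$ with zero mean, \eqref{NS} has a solution
$u\in W^2_q(\bT^d)$, $P\in W^1_q(\bT^d)$. If in addition
$f\in C^\infty(\bT^d)$, there is a solution with
$u,P\in C^\infty(\bT^d)$.
\end{theorem}

In the whole space the force may be any element of weak $L_{d/3}$.

\begin{theorem}\label{T2}
Let $d\ge7$ and $\|f\|_{L_{d/3,\infty}(\bR^d)}\le F<\infty$. Then
\eqref{NS} has a weak solution in $\bR^d$ such that
\begin{equation}\label{whole}
\|u\|_{\dot E_{4,1}}+\|Du\|_{\dot E_{2,2}}+\|P\|_{\dot E_{2,2}}
\le N(d,F)
\end{equation}
and the following assertions hold.

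(a) If $G$ is open, $d/3\le q<\infty$, and $f\in L_{q,\loc}(G)$, then
$u\in W^2_{q,\loc}(G)$. If $f\in C^\infty(G)$, then
$u,P\in C^\infty(G)$.

(b) If $|f(x)|\le M|x|^{-3}$, then
\begin{equation}\label{point}
|x|\,|u(x)|+|x|^2|Du(x)|\le N(d,M).
\end{equation}

(c) If $f$ is bounded and has compact support, then
$|u(x)|\le N(1+|x|)^{2-d}$ with $N=N(d,f)$.
\end{theorem}

The solution can be made to inherit the self-similarity of the force.

\begin{theorem}\label{T3}
Let $d\ge7$ and let $H$ be either $(0,\infty)$ or
$\{\lambda_0^n:n\in\bZ\}$ with $\lambda_0>1$. Suppose that
$|f(x)|\le M|x|^{-3}$ and $f(x)=\lambda^3f(\lambda x)$ for
$\lambda\in H$. Then \eqref{NS} has a weak solution in $\bR^d$ which
satisfies \eqref{point} and $u(x)=\lambda u(\lambda x)$ for
$\lambda\in H$.
\end{theorem}

The core of the paper is the following a priori estimate.

\begin{theorem}\label{T4}
Let $m$ satisfy \eqref{m}. Let $u,P,f\in C^\infty(\bT^d)$ have zero
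means and satisfy \eqref{NS}, with $\Div f=0$ and
$\|f\|_{L_{m,\infty}(\bT^d)}\le F$. Then
\begin{equation}\label{apriori}
\|u\|_{E_{4,1}}+\|Du\|_{E_{2,2}}+\|P\|_{E_{2,2}}
+\|\theta_+\|_{L_{m^*,\infty}(\bT^d)}\le N(d,m,F).
\end{equation}
\end{theorem}

\begin{remark}
Together with \cite{St} and \cite{LY}, which cover $d=5,6$, Theorem
\ref{T2} gives regular decaying solutions for bounded compactly
supported forces in every dimension $d\ge5$. Theorem \ref{T3} with
$H=(0,\infty)$ removes the restriction $d\le16$ of \cite{BGLWX}. As far
as we know, the results for general large forces in $L_{d/3}$ and
$L_{d/3,\infty}$ are new for $7\le d\le15$ as well.
\end{remark}

\begin{remark}
For $d=5,6$ the condition $q>2$ keeps us above the invariant exponent.
We do not assert that every weak solution is regular, and we prove
nothing about the Dirichlet problem.
\end{remark}

\section{Solutions in a ball}\label{sB}

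In this section $u,P,f$ are smooth and satisfy \eqref{NS} and
$\Div f=0$ near $\bar B_1$. The constants $N$ depend only on $d$. We
have
\begin{equation}\label{ell}
\Delta u^j=D_i\omega^{ij},\qquad
-\Delta P=D_{ij}(u^iu^j)=|Du|^2-\tfrac12|\omega|^2 .
\end{equation}
Multiplying \eqref{NS} by $u$ we get
\begin{equation}\label{energy}
-\tfrac12\Delta|u|^2+|Du|^2+u^iD_i\theta=f\cdot u,
\end{equation}
and adding the equation for $P$ gives \eqref{head}.

\begin{remark}\label{sing}
For the sake of Theorem \ref{T3} we allow one exceptional point $x_0$,
near which $D^ku$, $D^kP$, $D^kf$ are of order $|x-x_0|^{-1-k}$,
$|x-x_0|^{-2-k}$, $|x-x_0|^{-3-k}$. The integrations by parts below
remain valid, because the boundary terms on $\partial B_\eta(x_0)$ are
$O(\eta^{d-4})$.
\end{remark}

Denote by $u_\nu=u\cdot x/|x|$ the radial component of $u$ and put
$$
[g]_r=r^{2-d}\int_{B_r}g\,dx,\qquad
Y(r)=\big[|u|^2+|\theta|\big]_r,\qquad
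Z(r)=\big[u_\nu^2+|\theta|\big]_r .
$$
The first lemma is a form of the weighted identity used in \cite{FR94},
\cite{FR95a}, and \cite{St}.

\begin{lemma}\label{mono}
Let $0<\rho\le R\le1$ and $[\theta_+]_r\le\tau$ for $r\in[\rho,R]$.
Then
$$
Y(\rho)+\int_\rho^RZ(r)\,\frac{dr}r\le
NY(R)+N\tau\big(1+\ln(R/\rho)\big).
$$
\end{lemma}

\begin{proof}
Set $h(r)=\max(\rho,r)^{2-d}-\max(R,r)^{2-d}$. The field $xh(|x|)$ is
the gradient of a function $\psi\in W^2_\infty$ vanishing outside
$B_R$. By \eqref{ell}, $\int(P\Delta\psi+u^iu^jD_{ij}\psi)\,dx=0$.
Substituting $P=\theta-|u|^2/2$ we find
$$
\int\theta\,\big(d\,h+|x|h'\big)\,dx=
\int\Big(\tfrac12|u|^2\big((d-2)h+|x|h'\big)-|x|h'u_\nu^2\Big)\,dx .
$$
For our $h$ this reads
\begin{equation}\label{ident}
\Phi(R)-\Phi(\rho)=J\big((d-2)u_\nu^2-2\theta\big),
\end{equation}
where
$$
\Phi(r)=\Big[\frac{d-2}2|u|^2-d\,\theta\Big]_r,\qquad
J(g)=\int_{B_R\setminus B_\rho}g\,|x|^{2-d}\,dx .
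$$
We have $-2\theta\ge|\theta|-3\theta_+$,
$\Phi(\rho)\ge Y(\rho)-2d\tau$, and $\Phi(R)\le d\,Y(R)$. Hence
\begin{equation}\label{mono1}
Y(\rho)+J(u_\nu^2+|\theta|)\le d\,Y(R)+2d\tau+3J(\theta_+).
\end{equation}
Integration by parts in the radial variable yields
$$
J(g)=[g]_R-[g]_\rho+(d-2)\int_\rho^R[g]_r\,\frac{dr}r .
$$
Therefore $J(\theta_+)\le\tau+(d-2)\tau\ln(R/\rho)$. The left-hand side
of \eqref{mono1} is at least $Y(\rho)$. Since $Z(\rho)\le Y(\rho)$, it
is also at least $(d-2)\int_\rho^RZ(r)\,dr/r$.
\end{proof}

In the next estimate the tangential part of $u$ enters only through
$f\cdot u$.

\begin{lemma}\label{vort}
Let $S>0$ be such that
$$
Z(1)+\|\theta_+\|_{L_2(B_1)}+\int_{B_1}|f|\,|u|\,dx\le S .
$$
Then $\|\omega\|_{L_{4/3}(B_{1/2})}\le N(S^{1/2}+S^{3/4})$.
\end{lemma}

\begin{proof}
Put $\phi(t)=(1+t_-/S)^{-1/2}$ and $\Psi(t)=\int_0^t\phi(s)\,ds$. The
function $\phi$ is Lipschitz and nondecreasing, and $0<\phi\le1$. Also
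$|\Psi(t)|\le t_++2(St_-)^{1/2}$, so that
$\|\Psi(\theta)\|_{L_2(B_1)}\le3S$.

Take a radial $\zeta\in C_0^\infty(B_1)$ with $0\le\zeta\le1$ and
$\zeta=1$ in $B_{1/2}$. Multiply \eqref{head} by $\zeta\phi(\theta)$,
integrate by parts, and drop the nonnegative term
$\zeta\phi'(\theta)|D\theta|^2$. This gives
$$
\frac12\int\zeta\phi(\theta)|\omega|^2\,dx\le
\int\Psi(\theta)\big(\Delta\zeta+u\cdot D\zeta\big)\,dx+S .
$$
Since $\zeta$ is radial, $|u\cdot D\zeta|\le N|u_\nu|$. Also
$\|u_\nu\|_{L_2(B_1)}\le S^{1/2}$. Thus the right-hand side is at most
$N(S+S^{3/2})$. By H\"older's inequality
$$
\|\omega\|^2_{L_{4/3}(B_{1/2})}\le
\int_{B_{1/2}}\phi(\theta)|\omega|^2\,dx\,
\Big(\int_{B_{1/2}}\big(1+\theta_-/S\big)\,dx\Big)^{1/2},
$$
and the last factor is at most $N$.
\end{proof}

\begin{lemma}\label{back}
Let $\|uI_{B_1}\|_{E_{1,1}}\le K$ and
$\Omega=\|\omega\|_{L_{4/3}(B_{1/2})}$. Then for
$\varepsilon\in(0,1/4]$
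$$
\big[|u|^2\big]_\varepsilon\le
N\varepsilon K^2+N\varepsilon^{2-d}K\Omega .
$$
\end{lemma}

\begin{proof}
Write $B=B_{1/2}$ and $v^j=D_i\cN*(\omega^{ij}I_B)$. Then
$|v|\le N\cR(|\omega|I_B)$ and $\|v\|_{L_1(B)}\le N\Omega$. By
\eqref{ell}, $u-v$ is harmonic in $B$, so $|u-v|\le N(K+\Omega)$ in
$B_{1/4}$. Consequently,
\begin{equation}\label{back1}
\int_{B_\varepsilon}|u|^2\,dx\le N\varepsilon^{d-1}K(K+\Omega)
+N\int_B|\omega|\,\cR(|u|I_B)\,dx .
\end{equation}
For $x\in B$ H\"older's inequality gives
$$
\big(\cR(|u|I_B)(x)\big)^4\le
\Big(\int_B\frac{|u(y)|\,dy}{|x-y|^{d-7/6}}\Big)^3
\int_B\frac{|u(y)|\,dy}{|x-y|^{d-1/2}} .
$$
Summing over dyadic annuli around $x$, we see that the first integral
on the right is at most $NK$. The second one, integrated over $x\in B$,
is at most $NK$ too. Hence $\|\cR(|u|I_B)\|_{L_4(B)}\le NK$, and the
last term in \eqref{back1} does not exceed $NK\Omega$.
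\end{proof}

We now combine the three lemmas. The result will be used twice: to
bound the Morrey norm of $u$, and then to make it small on small balls.

\begin{theorem}\label{key}
Let $K,\tau>0$ be such that
$\|(|u|^2+|\theta|)I_{B_1}\|_{E_{1,2}}\le K^2$ and
\begin{equation}\label{tau}
r^2\Big(\fint_{B_r}\theta_+^2\,dx\Big)^{1/2}
+r^4\fint_{B_r}|f|\,|u|\,dx\le\tau,\qquad 0<r\le1 .
\end{equation}
Take $\varepsilon\in(0,1/4]$ and $\ell\ge2\ln(1/\varepsilon)$, and set
$S=K^2/\ell+\tau$. Then for all $r\le e^{-\ell}$
\begin{equation}\label{keyest}
Y(r)\le N\varepsilon K^2+N\ell\tau
+N\varepsilon^{2-d}\big(S+KS^{1/2}+KS^{3/4}\big).
\end{equation}
\end{theorem}

\begin{proof}
The hypotheses are preserved by \eqref{dil} with $\lambda\le1$, so we
may assume that $r=e^{-\ell}$. Note that $\ell\ge1$. Lemma \ref{mono}
with $\rho=e^{-\ell/2}$ and $R=1$ gives
$$
\int_{e^{-\ell/2}}^1Z(s)\,\frac{ds}s\le NK^2+N\ell\tau .
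$$
Hence $Z(s)\le NS$ for some $s\in[e^{-\ell/2},1]$. Apply Lemmas
\ref{vort} and \ref{back} to the solution dilated with $\lambda=s$.
Since also $[|\theta|]_{\varepsilon s}\le\varepsilon^{2-d}Z(s)$, we get
$$
Y(\varepsilon s)\le N\varepsilon K^2
+N\varepsilon^{2-d}\big(S+KS^{1/2}+KS^{3/4}\big).
$$
Finally, $\varepsilon s\ge e^{-\ell}$, and Lemma \ref{mono} yields
$Y(e^{-\ell})\le NY(\varepsilon s)+N\ell\tau$.
\end{proof}

\section{Proof of Theorem \ref{T4}}\label{sA}

\emph{Step 1: the head pressure.} Since $m>2$, we have
$\|f\|_{L_2(\bT^d)}\le N$. Integration of \eqref{energy} gives
$\|u\|_{W^1_2(\bT^d)}\le N$. By the Sobolev and Calder\'on--Zygmund
inequalities, $|u|^2$ and $P$ are bounded in $L_{d/(d-2)}(\bT^d)$. In
particular,
\begin{equation}\label{L1}
\int_{\bT^d}\big(|u|^2+|\theta|\big)\,dx\le N .
\end{equation}
Define the finite number $K\ge1$ by
$$
K^2=1+\big\||u|^2+|\theta|\big\|_{E_{1,2}} .
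$$
For $k>0$ multiply \eqref{head} by $\min((\theta-k)_+,k)$ and integrate
over $\bT^d$. The transport term disappears because $\Div u=0$, and we
obtain
\begin{equation}\label{trunc}
\int_{\{k<\theta<2k\}}|D\theta|^2\,dx\le
k\int_{\{\theta>k\}}|f|\,|u|\,dx .
\end{equation}
Lemma \ref{level} (a) with $g=|f|$ and $h=|u|$, together with
\eqref{L1}, gives
\begin{equation}\label{thetaK}
\|\theta_+\|_{L_{m^*,\infty}(\bT^d)}\le NK .
\end{equation}

\emph{Step 2: the bound on $K$.} Recall that $d/m^*\le2$ and
$d/m\le3$. By \eqref{kol2} and \eqref{thetaK}, condition \eqref{tau}
holds with $\tau=N_1K$, wherever we place the origin. Take
$\varepsilon$ and $\ell$ as in Theorem \ref{key}. For $r\le e^{-\ell}$
we have \eqref{keyest}. For $e^{-\ell}\le r\le1$, Lemma \ref{mono} with
$R=1$ and \eqref{L1} give $Y(r)\le N\ell K$. Taking the supremum over
$r$ and over the position of the origin, we find
\begin{equation}\label{close}
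K^2\le N_0\varepsilon K^2+N\ell K
+N\varepsilon^{2-d}\big(S+KS^{1/2}+KS^{3/4}\big),
\end{equation}
where $N_0=N_0(d)$ and $S=K^2/\ell+N_1K$. Fix $\varepsilon$ so that
$N_0\varepsilon\le1/2$ and choose
$$
\ell=K^{3/4}+2\ln(1/\varepsilon).
$$
Then $S\le NK^{5/4}$ and $\ell K\le NK^{7/4}$, so that \eqref{close}
implies $K^2\le NK^{31/16}$. Thus $K\le N$, and \eqref{thetaK} bounds
the last term in \eqref{apriori}.

\emph{Step 3: the remaining norms.} Put
$X=\|Du\|_{E_{2,2}}<\infty$. Take a ball of radius at most one and turn
it into $B_1$ by a shift and a dilation. By a covering argument, the
bounds expressed by the Morrey norms persist for radii up to $5$, with
an extra factor $N(d)$.

Let $\mathbb M$ be the Hardy--Littlewood maximal function of
$|Du|I_{B_5}$. Following Hedberg \cite{He}, for $x\in B_4$ and $r\le1$
write
$$
|u(x)|\le\fint_{B_r(x)}|u|\,dy
+N\int_{B_r(x)}\frac{|Du(y)|\,dy}{|x-y|^{d-1}}
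\le Nr^{-1}+Nr\,\mathbb M(x).
$$
The choice $r=(1+\mathbb M(x))^{-1/2}$ gives
$|u|^2\le N(1+\mathbb M)$ in $B_4$. By the maximal theorem,
$\|u\|^2_{L_4(B_4)}\le N(1+X)$.

By \eqref{ell}, $P+D_{ij}\big(\cN*(u^iu^jI_{B_4})\big)$ is harmonic in
$B_4$. Hence
$$
\|P\|_{L_2(B_2)}\le N\|u\|^2_{L_4(B_4)}+N\|P\|_{L_1(B_4)}\le N(1+X).
$$
Also $\|u\|_{L_2(B_2)}+\|f\|_{L_2(B_2)}\le N$. Integrating
\eqref{energy} against a cutoff function, we get
$$
\int_{B_1}|Du|^2\,dx\le
N\int_{B_2}\big(|u|^2+|\theta|\,|u|+|f|\,|u|\big)\,dx\le N(1+X).
$$
The original ball was arbitrary, so $X^2\le N(1+X)$ and $X\le N$. The
estimates of $u$ and $P$ obtained along the way now yield
\eqref{apriori}. \qed

\section{Interior regularity}\label{sI}

Here $u,P,f$ are smooth near $\bar B_1$, with no exceptional point, and
satisfy \eqref{NS} and $\Div f=0$. We first treat $u$ as a drift of
small Morrey norm and absorb it, as is done with the drift in
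\cite{Kr}. For an earlier smallness criterion valid in all dimensions
see \cite{TX}.

\begin{lemma}\label{eps}
Let $d/3\le q<\infty$. There is $\delta=\delta(d,q)\in(0,1]$ such that
$\|uI_{B_1}\|_{E_{2,1}}\le\delta$ implies
$$
\|u\|_{W^2_q(B_{1/8})}\le N(d,q)M^3,\qquad
M:=1+\|f\|_{L_q(B_1)}.
$$
\end{lemma}

\begin{proof}
For $R\in[1/2,1]$ define $h_R$ by
\begin{equation}\label{rep}
u=\Gamma*(fI_{B_R})-D_j\Gamma*(u^juI_{B_R})+h_R .
\end{equation}
Then $\|h_R\|_{L_1(B_1)}\le NM$. In $B_R$ the field $h_R$ solves the
homogeneous Stokes system and hence is biharmonic. Therefore
$|D^kh_R|\le NM(R-\rho)^{-d-k}$ in $B_\rho$ for $\rho<R$ and $k=0,1$.

The first term on the right in \eqref{rep} has norm at most $NM$ in
$W^2_q(B_1)$. Since $q\ge d/3$,
\begin{equation}\label{emb}
W^2_q(B_1)\subset L_{3q}(B_1)\cap W^1_{3q/2}(B_1).
\end{equation}
The second term is dominated by $N\cR(|u|^2I_{B_R})$, and
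$\|uI_{B_1}\|_{\dot E_{2,1}}\le N\delta$. So \eqref{FP} with $s=3q$
gives
$$
\|u\|_{L_{3q}(B_\rho)}\le N_1\delta\|u\|_{L_{3q}(B_R)}
+NM(R-\rho)^{-d}.
$$
Choose $\delta$ with $N_1\delta\le2^{-d-1}$ and iterate along the radii
$1-2^{-n}$, $n\ge1$. As $u$ is bounded in $B_1$, we get
$\|u\|_{L_{3q}(B_{1/2})}\le NM$.

Now \eqref{rep} with $R=1/2$, \eqref{emb}, and the
Calder\'on--Zygmund inequality give
$\|Du\|_{L_{3q/2}(B_{1/4})}\le NM^2$. Hence
$g=(f-u^iD_iu)I_{B_{1/4}}$ satisfies $\|g\|_{L_q}\le NM^3$. Since
$u-\Gamma*g$ is biharmonic in $B_{1/4}$, the assertion follows.
\end{proof}

The smallness assumption can be dropped if $\theta_+$ is under control.

\begin{theorem}\label{local}
Let $m\le q<\infty$ and
$$
\|(|u|^2+|\theta|)I_{B_1}\|_{E_{1,2}}
+\|\theta_+\|_{L_{m^*,\infty}(B_1)}+\|f\|_{L_q(B_1)}\le M .
$$
Let $\mu$ be a function with $\mu(0+)=0$ such that
$\|f\|_{L_m(A)}\le\mu(t)$ whenever $A\subset B_1$ and $|A|\le t$. Then
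$$
\|u\|_{W^2_q(B_{1/8})}\le N(d,m,q,M,\mu).
$$
If $q>m$, one can take $\mu(t)=Mt^{1/m-1/q}$.
\end{theorem}

\begin{proof}
The last statement is H\"older's inequality. Take
$\zeta\in C_0^\infty(B_{1/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in
$B_{1/4}$. For $n\ge1$ put $v=\zeta\theta-n$. By \eqref{head},
$$
-\Delta v+u^iD_iv\le\zeta f\cdot u
+\theta\,(u\cdot D\zeta+\Delta\zeta)-2\Div(\theta D\zeta).
$$
Multiply by $\min((v-k)_+,k)$, which has compact support in $B_{1/2}$,
and integrate. The transport term again disappears. Since $\theta>0$ on
$A_n:=\{v>0\}$, we get
$$
\int_{\{k<v<2k\}}|Dv|^2\,dx\le
Nk\int_{\{v>k\}}(|f|+\theta_+)(1+|u|)\,dx
+N\int_{\{k<v<2k\}}\theta_+|Dv|\,dx .
$$
By Young's inequality, \eqref{DG} holds with
$$
g=N(|f|+\theta_+)I_{A_n},\qquad h=(1+|u|)I_{B_{1/2}}.
$$
Extend $v,g,h$ periodically from $[-1/2,1/2)^d$ and apply Lemma
\ref{level} (a). We have $v_+\le\theta_+I_{A_n}$ and
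$|A_n|\le t_n:=(M/n)^{m^*}$. Using \eqref{kol} we obtain
$$
\|(\theta-n)_+\|_{L_{m^*,\infty}(B_{1/4})}\le
N\mu(t_n)+Nt_n^{1/m-1/m^*}=:\eta_n,
$$
and $\eta_n\to0$ as $n\to\infty$. By \eqref{kol2}, for any ball
$B\subset B_{1/4}$ of radius $r$,
$$
r^2\Big(\fint_B\theta_+^2\,dx\Big)^{1/2}+r^4\fint_B|f|\,|u|\,dx
\le nr^2+N\eta_n+N\mu(|B|).
$$
Hence for each $\tau>0$ there is $R\in(0,1/16]$, depending only on
$\tau$ and the data, such that the left-hand side is at most $\tau$
whenever $r\le R$.

For $x\in B_{3/16}$ apply Theorem \ref{key}, with $K^2=M$, to the ball
$B_R(x)$ rescaled to $B_1$. The right-hand side of \eqref{keyest} can
be made as small as we wish: choose first $\varepsilon$ small, then
$\ell$ large, and then $\tau$ small. In this way we find $r_0\le1/32$,
depending only on the data, such that
$$
r^2\fint_{B_r(x)}|u|^2\,dy\le\delta^2,\qquad
x\in B_{3/16},\quad r\le r_0,
$$
where $\delta$ is from Lemma \ref{eps}. That lemma now applies, after
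rescaling, to each ball $B_{r_0}(y)$ with $y\in B_{1/8}$. A finite
covering of $B_{1/8}$ finishes the proof.
\end{proof}

\section{Proof of Theorems \ref{T1}, \ref{T2}, and \ref{T3}}\label{sE}

We use the Leray--Schauder theorem in the following form (Theorem 11.6
of \cite{GT}). Let $\mathcal X$ be a Banach space and let
$T:\mathcal X\times[0,1]\to\mathcal X$ be continuous and compact, with
$T(\cdot,0)=0$. If the solutions of $u=T(u,\sigma)$, $\sigma\in[0,1]$,
form a bounded set, then $T(\cdot,1)$ has a fixed point. We take
\begin{equation}\label{homot}
T(u,\sigma)=\cS\big((2\sigma-1)_+f-\min(2\sigma,1)D_j(u^ju)\big),
\end{equation}
where $\cS$ is a solution operator of the Stokes system.

\medskip
{\bf Proof of Theorem \ref{T1}.} The Helmholtz projection is bounded in
$L_q(\bT^d)$ and preserves smoothness, and gradients can be included in
$DP$. So we assume that $\Div f=0$. The number $m=\min(q,d/2)$
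satisfies \eqref{m}.

Let $f$ be smooth. Let $\mathcal X$ consist of the continuous
divergence-free fields on $\bT^d$ with zero mean, and let $\cS g$ be
the periodic solution with zero mean of the Stokes system with force
$g$. The operators $\cS D_j$ are bounded from $L_p$ to $W^1_p$ for
$1<p<\infty$. Hence $T$ is continuous and compact, and the usual
bootstrap shows that its fixed points are smooth.

For $\sigma\le1/2$ the fixed points vanish by the energy identity. For
$\sigma\ge1/2$ they solve \eqref{NS} with the force $(2\sigma-1)f$. By
Theorem \ref{T4} and Theorem \ref{local} with exponent $2d$, they are
bounded in $W^2_{2d}(\bT^d)$, and hence in $\mathcal X$. Thus a smooth
solution exists.

For $f\in L_q$ let $f_n$ be its mollifications and $u_n$ the
corresponding smooth solutions. Since $f_n\to f$ in $L_q$, the
functions $|f_n|^m$ are uniformly integrable. By Theorems \ref{T4} and
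\ref{local}, the $u_n$ are bounded in $W^2_q(\bT^d)$. A subsequence
converges weakly in $W^2_q$ and strongly in $L_2$ to a solution $u$.
By \eqref{emb}, $DP=f+\Delta u-u^iD_iu\in L_q$. \qed

\medskip
{\bf Proof of Theorem \ref{T2}.} Take $m=d/3$. For $n\ge4$ mollify
$fI_{B_{n/4}}$ at scale $1/n$ and extend the result periodically from
the cube $Q_n=[-n/2,n/2)^d$. Call this field $f_n$ and write
$$
f_n=c_n+\hat f_n+D\phi_n,
$$
where $c_n$ is constant, $\hat f_n$ and $\phi_n$ are periodic with zero
means, and $\Div\hat f_n=0$. By \eqref{kol}, $|c_n|\le NFn^{-3}$. By
the Calder\'on--Zygmund and Sobolev inequalities and real
interpolation,
\begin{equation}\label{helm}
\|\hat f_n\|_{L_{d/3,\infty}(Q_n)}+\|D\phi_n\|_{L_{d/3,\infty}(Q_n)}
+\|\phi_n\|_{L_{d/2,\infty}(Q_n)}\le N(d)F .
\end{equation}
The constant is independent of $n$ by scaling.

Theorem \ref{T1}, after a dilation, provides smooth $n$-periodic
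solutions $(u_n,P_n)$ with zero means and force $\hat f_n$. For
$m=d/3$ the estimate \eqref{apriori} is invariant under dilations, the
radii being limited by the period. Hence the positive parts of the head
pressures $|u_n|^2/2+P_n$ are bounded in $L_{d/2,\infty}(Q_n)$. Also
$(u_n,P_n+\phi_n)$ satisfies \eqref{whole} with the suprema restricted
to $r\le n$.

Along a subsequence, $u_n\to u$ weakly in $W^1_{2,\loc}$ and strongly
in $L_{2,\loc}$, and $P_n+\phi_n\to P$ weakly in $L_{2,\loc}$. Since
$f_n-c_n\to f$ in $L_{2,\loc}$, the limit solves \eqref{NS} and
satisfies \eqref{whole}.

(a) Let $f$ be of class $L_q$ in a ball. After a shift and a dilation
this ball is $B_2$. In $B_{3/2}$ we have $\Delta\phi_n=\Div f_n$, so
that
$$
D\phi_n=DD_j\big(\cN*(f_n^jI_{B_{3/2}})\big)+h_n
$$
with $h_n$ harmonic. The first term on the right converges in $L_q$,
and its norm in $L_2$ is at most $NF$. By \eqref{helm},
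$\|h_n\|_{L_1(B_{3/2})}\le NF$, so $|h_n|\le NF$ in $B_1$. It follows
that $|\hat f_n|^{d/3}$ are uniformly integrable in $B_1$ and
\begin{equation}\label{projloc}
\limsup_{n\to\infty}\|\hat f_n\|_{L_q(B_1)}
\le N(d,q)\big(F+\|f\|_{L_q(B_2)}\big).
\end{equation}
By Theorem \ref{local}, $u\in W^2_q(B_{1/8})$. If $q>d/3$, its norm
there is bounded in terms of $d$, $q$, $F$, and $\|f\|_{L_q(B_2)}$. If
$f$ is smooth, then $u$ is locally bounded, and the interior regularity
theory for the Stokes system shows that $u$ and $P$ are smooth.

(b) Here we may take $F=N(d)M$. Apply the bound just obtained, with
$q=2d$, to the ball $B_{|x|/2}(x)$ rescaled to $B_2$, and use the
embedding $W^2_{2d}\subset C^1$.

(c) By (a) and (b), $u$ is bounded and satisfies \eqref{point}. Put
$p=2d/(d-2)$. The energy identity and Sobolev's inequality give
$$
\|u_n\|_{L_p(Q_n)}\le N\|Du_n\|_{L_2(Q_n)}
\le N\|f\|_{L_{2d/(d+2)}},
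$$
so $u\in L_p(\bR^d)$. Suppose that $|u(x)|=\kappa/|x|$. By
\eqref{point}, $|u|\ge\kappa/(2|x|)$ in a ball of radius
$\kappa|x|/N$, whence $\kappa^{d+p}|x|^{d-p}\le N$. Since $p<d$, this
shows that $|u|\le N(1+|x|)^{-\alpha}$ for some $\alpha>1$. Next,
\begin{equation}\label{mild}
u=\Gamma*f-D_j\Gamma*(u^ju),
\end{equation}
because the difference of the two sides is biharmonic and tends to zero
at infinity. For $1<s<d$ we have
$\cR\big((1+|\cdot|)^{-s}\big)\le N(1+|\cdot|)^{1-s}$. Taking
$s=\min(2\alpha,d-1)$, we see from \eqref{mild} that $\alpha$ can be
replaced with $\min(2\alpha-1,d-2)$. After finitely many steps we reach
$\alpha=d-2$. \qed

\medskip
{\bf Proof of Theorem \ref{T3}.} Take $m=d/3$. Say that $g$ has degree
$-j$ if $g(x)=\lambda^jg(\lambda x)$ for $\lambda\in H$.

Assume first that $f$ is smooth outside the origin. Put
$\hat f=f-D(D_j\cN*f^j)$. This field is divergence free, has degree
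$-3$, and is smooth outside the origin. Its norm in $L_{d/3,\infty}$ is
at most $NM$. As in \eqref{projloc}, after $B_{|x|/2}(x)$ is rescaled
to $B_2$, its norm in $L_{2d}(B_1)$ is at most $NM$.

Let $u$ be a solution of degree $-1$, smooth outside the origin, with
the force $t\hat f$, $t\in[0,1]$. Then $DP$ has degree $-3$. We
normalize $P$ to vanish at infinity, so that $P$ and $\theta$ have
degree $-2$. Remark \ref{sing} applies, $\theta\in W^1_{2,\loc}$
because $d\ge7$, and
$$
K^2:=1+\big\||u|^2+|\theta|\big\|_{\dot E_{1,2}}<\infty .
$$
The sets $\{\theta>k\}$, $k>0$, are bounded, so \eqref{trunc} holds in
$\bR^d$ with $t\hat f$ in place of $f$. By Lemma \ref{level} (b),
\begin{equation}\label{ss}
\|\theta_+\|_{L_{d/2,\infty}(\bR^d)}\le NtK .
\end{equation}
Thus the hypotheses of Theorem \ref{key} hold with $\tau=N_1K$ after
every shift and every dilation. Therefore \eqref{keyest} is valid for
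all balls, and we get \eqref{close}. As in Section \ref{sA}, it follows
that $K\le N(d,M)$. Theorem \ref{local} with $q=2d$ now gives
\eqref{point}.

If $t=0$, then $u=0$ (for homogeneous solutions this is known, see
\cite{Sv}). Indeed, $\theta\le0$ by \eqref{ss}. Since
$\Phi(\lambda r)=\Phi(r)$ for $\lambda\in H$, identity \eqref{ident}
shows that $\theta=0$. Then $\omega=0$ by \eqref{head}, so $u$ is
harmonic in $\bR^d$ and vanishes at infinity.

Let $\mathcal X$ be the space of continuous fields of degree $-1$ on
$\bR^d\setminus\{0\}$, with the norm $\sup|x|\,|u(x)|$. Define $T$ by
\eqref{homot}, where $\cS f=\Gamma*f$ and
$\cS D_j(u^ju)=D_j\Gamma*(u^ju)$. These integrals converge absolutely
and have degree $-1$. For $u$ in a bounded set they are uniformly
H\"older continuous on each annulus. Hence $T$ is continuous and
compact. Its fixed points are divergence free and smooth outside the
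origin.

For $0<\sigma\le1/2$ and a fixed point $u$, the field $2\sigma u$
solves \eqref{NS} with zero force, so $u=0$. For $\sigma\ge1/2$ a fixed
point solves \eqref{NS} with the force $(2\sigma-1)\hat f$ and a
suitable pressure, so it satisfies \eqref{point}. We conclude that
\eqref{mild} has a solution in $\mathcal X$ satisfying \eqref{point}.

In general $|x|^3f$ is a bounded function on the compact manifold
$(\bR^d\setminus\{0\})/H$. Approximate it almost everywhere by smooth
functions with the same bound. By \eqref{point}, a subsequence of the
corresponding solutions converges locally uniformly outside the origin.
The limit has degree $-1$ and satisfies \eqref{point}. By dominated
convergence it satisfies \eqref{mild}, and so it is a weak solution.
\qed

\section{Proof of Lemma \ref{level}}\label{sL}

We use truncation in the manner of Stampacchia and Maz'ya (see
\cite{Ma}). Each level set is assigned a radius, determined by the
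Dirichlet integral of a truncation of $v$. Lemma \ref{adams} shows that
the integral of $gh$ over the level set can be estimated as if that set
were a ball of this radius.

Denote by $K$ the Morrey norm of $h$ appearing in the assertion and put
$F=\|g\|_{L_{m,\infty}(Q)}$. We may assume that both are finite. Take
any $\Lambda>F(1+K)$. In case (a) we also require
$\Lambda\ge2\|v_+\|_{L_1(Q)}$. It suffices to prove that
$\|v_+\|_{L_{m^*,\infty}(Q)}\le N\Lambda$.

For $k>0$ set
$$
w_k=\min\big((v/k-1)_+,1\big),\qquad
\rho(k)^{d-2}=\int_Q|Dw_k|^2\,dx,\qquad A_k=\{v>2k\}.
$$
Then $w_k=1$ on $A_k$, and \eqref{DG} says that
\begin{equation}\label{DG2}
\rho(k)^{d-2}\le\int_{\{v>k\}}\big(k^{-1}gh+k^{-2}g^2\big)\,dx .
\end{equation}
Since $m>2$, we can fix $a\in(1,2)$ whose conjugate exponent $a'$ is
less than $m$. We claim that
\begin{equation}\label{cap}
|A_k|\le N\rho(k)^d,\qquad
\int_{A_k}h^a\,dx\le NK^a\rho(k)^{d-a}
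\end{equation}
for $k\ge\Lambda$ in case (a) and for all $k>0$ in case (b).

In case (b), $w_k$ has bounded support, and \eqref{cap} follows from
Sobolev's inequality and Lemma \ref{adams}. In case (a), $w_k$ vanishes
on at least half of the torus. By Poincar\'e's inequality,
$\|w_k\|^2_{W^1_2(\bT^d)}\le N\rho(k)^{d-2}$. Let $C$ be the unit cube
and let $\zeta\in C_0^\infty(\bR^d)$ equal one on $C$. We have
$\|hI_C\|_{\dot E_{a,1}}\le NK$, and the same two inequalities, applied
to $\zeta w_k$ and $hI_C$, give \eqref{cap}.

By H\"older's inequality, \eqref{kol}, and \eqref{cap},
$$
\int_{A_k}gh\,dx\le NF|A_k|^{1/a'-1/m}K\rho(k)^{d/a-1}
\le N\Lambda\rho(k)^{d-2-\gamma},
$$
$$
\int_{A_k}g^2\,dx\le NF^2|A_k|^{1-2/m}
\le N\Lambda^2\rho(k)^{d-2-2\gamma}.
$$
Here $d-2-2\gamma=d(1-2/m)>0$. Insert these bounds in \eqref{DG2} with
$2k$ in place of $k$. For the function
$y(k)=(k/\Lambda)^{1/\gamma}\rho(k)$ we obtain
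$$
y(2k)^{d-2}\le N\big(y(k)^{d-2-\gamma}+y(k)^{d-2-2\gamma}\big).
$$
Both exponents on the right lie in $(0,d-2)$, so by Young's inequality
\begin{equation}\label{rec}
y(2k)\le\tfrac12y(k)+N .
\end{equation}

In case (a), \eqref{DG2} and the bounds $\|g\|_{L_2(Q)}\le NF$,
$\|h\|_{L_2(Q)}\le NK$ give $y(\Lambda)\le N$. By \eqref{rec},
$y(k)\le N$ for $k=2^j\Lambda$, $j\ge0$. For these $k$, \eqref{cap}
yields
\begin{equation}\label{final}
|\{v>2k\}|\le N(\Lambda/k)^{d/\gamma}.
\end{equation}
As $|Q|=1$ and $d/\gamma=m^*$, this proves (a).

In case (b) we have $w_{\lambda^\gamma k}(x)=w_k(\lambda x)$. Hence
$\rho(\lambda^\gamma k)=\rho(k)/\lambda$ and
$y(\lambda^\gamma k)=y(k)$. The function $y$ is bounded on
$[1,\lambda^\gamma]$, because $Dv$ is square integrable over the
bounded set $\{v>1\}$. Thus $\sup y<\infty$, and \eqref{rec} gives
$\sup y\le N$. Therefore \eqref{final} holds for all $k>0$, which
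proves (b). \qed

\end{document}
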